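\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{coralph}[theoremalph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\proj}{proj}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{The Haagerup property for buildings\\ and Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a condition on the diagram and parameters of a thick, locally finite, regular building $\Delta$ which implies that $\Aut(\Delta)$ has the Haagerup property, and which is also necessary whenever $\Aut(\Delta)$ has a closed cocompact unimodular subgroup. As an application we determine which split Kac--Moody groups over finite fields have the Haagerup property, with no restriction on the type or on the field.
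\end{abstract}

\section{Introduction}

Let $\Delta$ be a building of type $(W,S)$, with $S$ finite and with Coxeter labels $m_{st}$. We always assume that $\Delta$ is thick, locally finite and regular: each panel of type $s$ contains $q_s+1$ chambers, where $2\leq q_s<\infty$. The group $\Aut(\Delta)$ of type-preserving automorphisms is then locally compact and second countable. A natural problem is to read off its actions on Hilbert spaces from the residues of rank two. These are recorded by the \emph{cosine matrix} $C$, which has $C_{ss}=1$ and $C_{st}=-\lambda_{st}$ for $s\neq t$, where
\begin{equation}\label{eq:lambda}
\lambda_{st}=\left(\frac{q_s+q_t+2\sqrt{q_sq_t}\cos(2\pi/m_{st})}{(q_s+1)(q_t+1)}\right)^{1/2}
\qquad\text{if }3\leq m_{st}<\infty,
\end{equation}
$\lambda_{st}=0$ if $m_{st}=2$, and $\lambda_{st}=1$ if $m_{st}=\infty$. For $J\subseteq S$ let $C_J$ be the corresponding principal submatrix. We call $J$ \emph{spherical} if $W_J=\langle J\rangle$ is finite.

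Dymara and Januszkiewicz proved Property (T) for buildings with finite labels and large thickness \cite{DJ}. In the sharper form due to Kassabov, the criterion is that $C$ be positive definite \cite{Kas}; see also \cite{GRO,Opp}. It applies to residues as well, so a non-spherical $J$ with $C_J$ positive definite obstructs the Haagerup property. We prove that there is no other obstruction.

\begin{theoremalph}\label{thm:A}
Let $\Delta$ be a thick, locally finite, regular building such that
\begin{equation}\label{eq:star}
C_J\text{ is positive definite only if }J\text{ is spherical.}\tag{$*$}
\end{equation}
Then $\Aut(\Delta)$ acts metrically properly on a finite product of real hyperbolic spaces, possibly of infinite dimension, and has the Haagerup property.
\end{theoremalph}

Together with the criterion above, this gives a characterisation.

\begin{coralph}\label{cor:B}
Let $\Delta$ be a thick, locally finite, regular building, and let $G\leq\Aut(\Delta)$ be closed and unimodular, with finitely many orbits of chambers. The following are equivalent:
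\begin{enumerate}[label=\roman*)]
\item $G$ has the Haagerup property;
\item every closed subgroup of $G$ with Property (T) is compact;
\item condition \eqref{eq:star} holds.
\end{enumerate}
\end{coralph}

This covers uniform lattices. It also covers closed chamber-transitive groups, which are generated by compact subgroups and so are unimodular.

The classical cases of Theorem \ref{thm:A} come from walls. If every non-spherical subset contains a label $\infty$, then $\Aut(\Delta)$ acts properly on a product of trees; see \cite{HP} for walls in hyperbolic buildings. When all labels are finite, these trees are absent. Caprace and Thom used the cubulation criterion of \cite{Ash20} to prove the Haagerup property for the Kac--Moody building of type $(4,4,4)$ over $\F_2$. They asked for further examples, and asked whether in minimal non-spherical type one always has either Property (T) or the Haagerup property \cite[Section 7]{CT}. The answer is yes, by Theorem \ref{thm:A} and Lemma \ref{lem:T}. In that special case one can work with the reflection representation of the Hecke algebra \cite{CIK}, whose invariant form has Gram matrix $C$. This representation, and modules induced from Hecke modules, are studied by Caprace, Lou\'e and Thom \cite{CLT}, and we make no claim of priority for the special case. The point of Theorem \ref{thm:A} is that the type is arbitrary. In general $C$ has many negative eigenvalues, and the labels $3$ prevent the Hecke algebra from retracting onto its parabolic subalgebras.

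Our construction shares its local-to-global approach with Ashcroft's link condition for the Haagerup property \cite{Ash21}. He chooses cutsets in the links of a CAT(0) complex whose weights match along edges, and splices them into a space with measured walls that is invariant under the whole automorphism group. We splice Lorentzian forms on spherical residues in place of cutsets. The braid relations take the place of his gluing equations, and CAT(0) convexity again rules out conflicts between distant choices. The main new step is the construction of the local data. For each minimal non-spherical $J$ we need a module over the Hecke algebra of \emph{all} of $W$ that has one negative direction and detects $J$. We obtain it from the numbers game, by rewiring a few edges and then making a perturbation of finite rank.

For Kac--Moody groups the condition can be tabulated. We write $(m_1,\dots,m_r)$ for the diagram on $r$ cyclically ordered vertices in which consecutive vertices have labels $m_1,\dots,m_r$, and all other pairs have label $2$.

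\begin{coralph}\label{cor:C}
Let $\Lambda$ be a minimal split Kac--Moody group over $\F_q$. Then $\Lambda$ has the Haagerup property if and only if its Coxeter diagram has no irreducible affine subdiagram of rank at least $3$, and $q\leq q_{\max}$ for each of its subdiagrams in the following table.
\[
\begin{array}{c|l}
q_{\max}&\text{subdiagram}\\ \hline
2&(2,4,6),\ (3,3,4),\ (3,3,3,4),\ (3,3,3,3,4)\\
3&(2,6,6),\ (3,4,3,4)\\
4&(3,3,6),\ (3,4,4)\\
5&(3,4,6),\ (4,4,4),\ (3,6,6)\\
7&(4,4,6)\\
8&(4,6,6)\\
9&(6,6,6)
\end{array}
\]
In all other cases $\Lambda$ has an infinite subgroup with Property (T).
\end{coralph}

In particular, affine subdiagrams are the only obstruction over $\F_2$.

\subsection{Structure of the paper}

Section \ref{sec:conditions} sorts the minimal non-spherical subsets into three kinds and defines the modules that we need. Section \ref{sec:forms} recalls how forms with one negative direction lead to the Haagerup property. In Section \ref{sec:splicing} we splice a module into such a form on the whole building, and in Section \ref{sec:modules} we construct the modules. Section \ref{sec:proof} establishes properness, and with it Theorem \ref{thm:A} and Corollary \ref{cor:B}. Corollary \ref{cor:C} is deduced in Section \ref{sec:KM}.

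\section{Some conditions on diagrams and modules}\label{sec:conditions}

Our references for buildings are \cite{AB,Dav}. We identify $\Delta$ with its set of chambers, and write $\delta\colon\Delta\times\Delta\to W$ for the Weyl distance and $\ell$ for the length function of $W$. Subdiagrams are always induced. We use two classical results.
\begin{itemize}
\item Every label lies in $\{2,3,4,6,8,\infty\}$. If $m_{st}=3$ then $q_s=q_t$. If $m_{st}=8$ then $2q_sq_t$ is a square, so that $q_s\neq q_t$ \cite{FeH}.
\item A minimal non-spherical diagram is irreducible affine or compact hyperbolic. With the labels above, the compact hyperbolic diagrams of rank at least $4$ are $(3,3,3,4)$, $(3,4,3,4)$ and $(3,3,3,3,4)$ \cite[Sections 6.8--6.9]{Hum}.
\end{itemize}

\begin{lemma}\label{lem:list}
If $J$ is irreducible affine of rank at least $3$, then $C_J$ is positive definite. If \eqref{eq:star} holds, then every minimal non-spherical $J$ is of one of the following kinds:
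\begin{enumerate}[label=\textup{(\Roman*)}]
\item $|J|\leq3$ and at most one label in $J$ equals $3$, or $J$ is $(3,4,3,4)$;
\item $J$ is $(3,3,6)$;
\item $J$ is $(3,3,4)$, $(3,3,3,4)$ or $(3,3,3,3,4)$, and $q_t=2$ for all $t\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\lambda_{st}<\cos(\pi/m_{st})$ whenever $3\leq m_{st}<\infty$. For $m_{st}=3$ this says that $\sqrt{q_s}/(q_s+1)<1/2$. For $m_{st}\geq4$ it holds because $q_s+q_t$ and $2\sqrt{q_sq_t}$ are both less than $(q_s+1)(q_t+1)/2$. For an affine diagram, the matrix with zero diagonal and other entries $\cos(\pi/m_{st})$ has spectral radius $1$. The first claim now follows from the Perron--Frobenius theorem.

The diagram $(3,3,8)$ cannot occur, since its parameters would all be equal. It remains to show that $C_J$ is positive definite for the diagrams in (III) when their common parameter $q$ is at least $3$. Here $C_J=1-\frac{\sqrt q}{q+1}B$, where $B$ is the adjacency matrix of a cycle with one edge of weight $\sqrt2$ and the others of weight $1$. Let $\theta$ equal $1$ at the ends of the heavy edge and $7/8$ elsewhere. Then $B\theta\leq2.29\,\theta$ coordinatewise. So $B$ has spectral radius at most $2.29<4/\sqrt3\leq(q+1)/\sqrt q$.
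\end{proof}

Vector spaces are real, and \emph{form} means symmetric bilinear form. We write $Q(\xi)=\ip\xi\xi$, and call $\xi$ \emph{negative} if $Q(\xi)<0$. The \emph{index} of a form is the largest dimension of a negative definite subspace.

\begin{definition}[\emph{Modules}]
A \emph{module} is a vector space $M$ with a non-degenerate form and self-adjoint idempotents $(e_s)_{s\in S}$ such that:
\begin{enumerate}[label=\roman*)]
\item each $K_s:=e_sM$ is positive definite, and
\item the operators $A_s:=1-(1+q_s^{-1})e_s$ satisfy the braid relation $A_sA_tA_s\cdots=A_tA_sA_t\cdots$, with $m_{st}$ factors on each side, whenever $m_{st}<\infty$.
\end{enumerate}
The module is \emph{unitary} if $M$ is a Hilbert space, and \emph{Lorentzian} if it has index one.
\end{definition}

Thus the operators $q_sA_s$ represent the generators of the Hecke algebra. For a reduced expression $w=s_1\cdots s_n$, the operator $A_w:=A_{s_1}\cdots A_{s_n}$ depends only on $w$, and its adjoint is $A_{w^{-1}}$. For $k\in K_s$ we write $\|k\|=Q(k)^{1/2}$.

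We need the representation theory of the dihedral Hecke algebra, which is due to Kilmoyer and Solomon \cite{KS}; see also \cite[Theorem 8.3.1]{GP}. In our notation it reads as follows.

\begin{lemma}\label{lem:dihedral}
Let $m_{st}<\infty$. The Hecke algebra of $\{s,t\}$ is split semisimple over $\R$, and its irreducible representations have dimension one or two. Those of dimension two are indexed by the integers $1\leq j<m_{st}/2$. In the $j$-th one, $e_s$ and $e_t$ are the orthogonal projections onto two lines in the Euclidean plane, and the cosine of the angle between them is given by \eqref{eq:lambda} with $2\pi j$ in place of $2\pi$.
\end{lemma}

In particular, the projections onto two unit vectors in the plane with inner product $-\lambda_{st}$ give a solution of the braid relation. This is also true, trivially, when $m_{st}=2$.

\begin{definition}[\emph{Essential modules}]
A Lorentzian module is \emph{$J$-essential} if $\sum_{t\in J}K_t$ contains a vector $u\neq0$ with $Q(u)\leq0$.
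\end{definition}

\section{Forms of index one and the Haagerup property}\label{sec:forms}

A second countable locally compact group has the Haagerup property if and only if it has a continuous, proper, conditionally negative definite function \cite[Theorem 2.1.1]{CCJJV}.

Let $V$ carry a form of index one, possibly degenerate. The orthogonal complement of a negative vector is then positive semidefinite, and it is positive definite if the form is non-degenerate. Any two negative vectors satisfy the reverse Cauchy--Schwarz inequality $\ip\xi\eta^2\geq Q(\xi)Q(\eta)$. If we divide $V$ by its radical and complete it, the negative lines form a real hyperbolic space $\mathbb H(V)$. The isometries of $V$ act on it, and $\cosh d(\R\xi,\R\eta)=|\ip\xi\eta|$ when $Q(\xi)=Q(\eta)=-1$.

The following is due to Faraut and Harzallah \cite{FaH}.

\begin{lemma}\label{lem:cnd}
Let $V$ have index one, and let $(x_c)$ be a family of vectors with $Q(x_c)=-1$. Then the kernel $\log|\ip{x_c}{x_d}|$ is conditionally negative definite.
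\end{lemma}

\begin{proof}
Fix $x_0$ with $Q(x_0)=-1$, and write $x_c=r_c(x_0+y_c)$ with $y_c\perp x_0$. Then $0\leq Q(y_c)<1$, and
\[
\log|\ip{x_c}{x_d}|=\log|r_c|+\log|r_d|-\sum_{k\geq1}\frac{\ip{y_c}{y_d}^k}{k}.
\]
Each kernel $\ip{y_c}{y_d}^k$ is positive semidefinite, by the Schur product theorem.
\end{proof}

\section{Splicing a Lorentzian module over a building}\label{sec:splicing}

Fix a Lorentzian module $M$. For $\Omega\subseteq\Delta$, let $V(\Omega)$ be the space of finitely supported functions $\Omega\to M$. We write $\xi_c$ for the function with value $\xi$ at $c$ and $0$ elsewhere, and define a form by
\[
\ip{\xi_c}{\eta_d}=\ip{\xi}{A_{\delta(c,d)}\eta}.
\]
The group $\Aut(\Delta)$ acts on $V(\Delta)$ by $g\xi_c=\xi_{gc}$. It preserves the form, and every vector has an open stabiliser.

\begin{theorem}\label{thm:splice}
The form on $V(\Delta)$ has index one.
\end{theorem}

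For positive definite $M$, statements of this kind were proved for $p$-adic groups by Barbasch and Moy \cite{BM}, and for amenable Coxeter groups by Bo\.zejko and Speicher \cite{BoS}. Our proof adds spherical residues in order of their distance from a base point. Related convexity arguments are used for affine buildings in \cite{MS,BeS}, to prove that certain resolutions are exact.

\subsection{Spherical residues}

\begin{lemma}\label{lem:local}
If $R$ is a spherical residue, then $V(R)$ has index one.
\end{lemma}

\begin{proof}
Let $I$ be the type of $R$. For $w\in W_I$, let $T_w$ be the $R\times R$ matrix with $T_w(c,d)=1$ if $\delta(c,d)=w$, and $0$ otherwise. Let $q_w$ be its row sum. These matrices form a basis of the Hecke algebra $H$ of $W_I$ \cite{Par}. So $T_w\mapsto q_wA_w$ is an action of $H$ on $M$ that respects adjoints.

Let $b=\prod_{s\in I}(1+T_s)/(1+q_s)$, in some order. The factors are the orthogonal projections of $\ell^2(R)$ that average over panels. Hence $b^n$ converges, in the finite-dimensional algebra $H$, to the projection $b_\infty$ onto the constants. On $M$ the factors act as $1-e_s$, and these operators do not increase $Q$. So if $x\in M$ is negative, then $x'=b_\infty x$ is negative, and $A_sx'=x'$ for all $s\in I$. The complement $N=x'^\perp$ is positive definite and $H$-invariant.

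Now $V(R)$ is the orthogonal sum of the functions with values in $\R x'$ and those with values in $N$. The first summand has index one, since $Q(\sum\theta_cx'_c)=Q(x')(\sum\theta_c)^2$. We show that the second is positive semidefinite.

Give $H$ the inner product $\tau(\xi^*\eta)$, where $\tau$ is the normalised matrix trace. Finitely many vectors of $N$ generate a finite-dimensional $H$-submodule. By semisimplicity and polar decomposition, this embeds isometrically and equivariantly in a sum of copies of $H$. So we may assume that $N=H$. Let $\xi,\eta\in H$ and $w=\delta(c,d)$. Since $\tau(T_v^*T_w)$ is $q_w$ for $v=w$ and $0$ otherwise,
\[
\ip{\xi_c}{\eta_d}=\frac{\tau(\xi^*T_w\eta)}{q_w}=\frac{\tau(T_w^*\xi\eta^*)}{q_w}=(\xi\eta^*)(c,d)=\sum_{r\in R}\xi(c,r)\eta(d,r).
\]
The right-hand side is an inner product in $\ell^2(R)$, as required.
\end{proof}

\subsection{Ordering the residues}

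Recall the gate property \cite[Section 5.3]{AB}. For a residue $R$ and a chamber $d$, there is a chamber $c=\proj_Rd\in R$ such that $\delta(c',d)=\delta(c',c)\delta(c,d)$, with lengths adding, for all $c'\in R$.

\begin{lemma}\label{lem:order}
There are spherical residues $R_0,R_1,\dots$ covering $\Delta$ such that the sets $\Omega_n=R_0\cup\dots\cup R_n$ satisfy $\proj_{R_n}(\Omega_{n-1})\subseteq\Omega_{n-1}$ for all $n\geq1$.
\end{lemma}

\begin{proof}
Let $X$ be the Davis realisation of $\Delta$ \cite[Chapter 18]{Dav}. It is a proper CAT(0) space, and is a locally finite union of compact sets $|c|$, one for each chamber. For $p\in X$, the set $R(p)=\{c:p\in|c|\}$ is a spherical residue. Apartments are convex copies of the Davis complex $\Sigma$ of $W$.

Fix $o\in X$. Enumerate the chambers as $c_0,c_1,\dots$ so that $h(c):=d(o,|c|)$ is non-decreasing. Let $p_n\in|c_n|$ be a point nearest to $o$, and put $R_n=R(p_n)$. Then $c_n\in R_n$.

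Let $i<n$ and $d\in R_i$, and put $c=\proj_{R_n}d$. If $p_i=p_n$, then $c=d$ and we are done. Otherwise, by the CAT(0) inequality, every interior point of $[p_n,p_i]$ is at distance less than $h(c_n)$ from $o$. We claim that the points of this segment close to $p_n$ lie in $|c|$. This gives $h(c)<h(c_n)$, and so $c\in\Omega_{n-1}$.

Choose an apartment containing $c$ and $d$. It contains the segment. Identify it with $\Sigma$ so that $c=1$ and $d=w$, and let $I$ be the type of $R_n$. For $t\in I$ the gate property gives $\ell(tw)>\ell(w)$. So $|1|$ and $|w|$ lie in the same closed half-space of the wall fixed by $t$. This half-space is convex, so it contains the segment. A point $p$ of the segment close enough to $p_n$ lies in $|v|$ for some $v\in W_I$, which we take of minimal length. Suppose that $\ell(tv)<\ell(v)$ for some $t\in I$. Then $|v|$ lies in the opposite half-space, so $p$ is fixed by $t$. Hence $p\in|tv|$, contradicting minimality. Therefore $v=1$.
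\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:splice}]
It is enough to show that each $V(\Omega_n)$ has index one. For $n=0$ this is Lemma \ref{lem:local}. Suppose it holds for $\Omega=\Omega_{n-1}$, and put $R=R_n$. Define a linear map $\pi\colon V(\Omega)\to V(R)$ by
\[
\pi(\eta_d)=(A_{\delta(c,d)}\eta)_c,\qquad c=\proj_Rd.
\]
By the gate property, $U:=(1-\pi)V(\Omega)$ is orthogonal to $V(R)$. By Lemma \ref{lem:order}, $U\subseteq V(\Omega)$ and $R\cap\Omega\neq\emptyset$. So $U$ is orthogonal to a negative vector of $V(\Omega)$, namely $x_c$ with $c\in R\cap\Omega$ and $x\in M$ negative. Hence $U$ is positive semidefinite.

Finally, $V(\Omega_n)=V(R)+U$. Adding an orthogonal positive semidefinite subspace does not change the index, so Lemma \ref{lem:local} completes the induction.
\end{proof}

\section{Constructing essential modules}\label{sec:modules}

In this section we prove the following. No chambers appear, and $a,b,c,d$ denote elements of $S$.

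\begin{theorem}\label{thm:essential}
Suppose that \eqref{eq:star} holds. Then for every minimal non-spherical $J\subseteq S$ there is a $J$-essential Lorentzian module.
\end{theorem}

\subsection{Unitary modules from the numbers game}

Call a family $\kappa=(\kappa_{st})_{s\neq t}$ of non-negative numbers \emph{admissible} if every pair with $m_{st}<\infty$ satisfies one of the following:
\begin{itemize}
\item $m_{st}\geq3$ and $\kappa_{st}\kappa_{ts}=4\cos^2(\pi/m_{st})$;
\item $m_{st}$ is even and $\kappa_{st}=\kappa_{ts}=0$.
\end{itemize}
The basic example is $\kappa^0$, with $\kappa^0_{st}=1$ if $m_{st}=3$, and $\kappa^0_{st}=0$ otherwise. As in the numbers game \cite[Section 4.3]{BB}, each $s$ acts on $\R^S$ by the linear involution
\[
(sz)_s=-z_s,\qquad (sz)_t=z_t+\kappa_{st}z_s\quad(t\neq s).
\]
Note that $s$ fixes $z$ exactly when $z_s=0$. We write $(\eps_s)$ for the standard basis of $\R^S$.

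Let $M_\kappa$ be the Hilbert space with orthonormal basis $\{[z]:z\in\R^S\}$. Whenever $z_s>0$, draw an arrow $z\xrightarrow{s}sz$ and assign to it the unit vector
\[
k_s(z)=\frac{\sqrt{q_s}\,[z]-[sz]}{\sqrt{q_s+1}}.
\]
Let $e_s$ be the orthogonal projection onto the closed span $K_s$ of the vectors of the $s$-arrows.

\begin{lemma}\label{lem:game}
Let $\kappa$ be admissible.
\begin{enumerate}[label=\roman*)]
\item $M_\kappa$ is a unitary module.
\item If $s\neq t$, and $s$ fixes an endpoint of a $t$-arrow, then the vector of that arrow is orthogonal to $K_s\cap K_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) The operator $q_sA_s$ sends $[z]$ to
\[
\sqrt{q_s}\,[sz],\qquad q_s[z],\qquad\text{or}\qquad\sqrt{q_s}\,[sz]+(q_s-1)[z],
\]
according as $z_s$ is positive, zero or negative. Let $m_{st}<\infty$. Put $m'=2$ if $\kappa_{st}=0$, and $m'=m_{st}$ otherwise. Since $\kappa_{st}\kappa_{ts}<4$, the space $\R^S$ is the direct sum of the fixed subspace $\{z_s=z_t=0\}$ and an invariant plane. On this plane $s$ and $t$ generate a reflection group of order $2m'$, with fundamental chamber $\{z_s,z_t\geq0\}$.

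So each $\langle s,t\rangle$-orbit has a unique point $y$ with $y_s,y_t\geq0$, and the stabiliser of $y$ is a standard parabolic subgroup. On the span of the orbit, the formulas above are those of Deodhar's parabolic module \cite{Deo} for the dihedral group of order $2m'$. This is the module induced from the character $T_r\mapsto q_r$ of the parabolic subalgebra, and $[wy]$ corresponds to $q_w^{-1/2}T_w\otimes1$ for a minimal coset representative $w$. Hence the braid relation of length $m'$ holds. If $m'=2$, it implies the braid relation of any even length.

ii) A vector in $K_s\cap K_t$ has coefficient zero at every point fixed by $s$. Its coefficients at the two ends of a $t$-arrow vanish together.
\end{proof}

We will also rewire these modules. Let $a,c\in S$ be distinct. In a direct sum of modules $M_\kappa$, let $y,y'$ be two points that are fixed by every $s\notin\{a,c\}$. Let $U$ be the isometry that exchanges $[y]$ and $[y']$ and fixes the other basis vectors. To \emph{rewire $c$ at $y,y'$} is to replace $e_c$ by $Ue_cU$. In other words, we exchange $y$ and $y'$ as endpoints of $c$-arrows.

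For $s\notin\{a,c\}$ the isometry $U$ commutes with $e_s$, so the new pair $(e_s,e_c)$ is conjugate to the old one. Therefore \emph{the braid relations and Lemma \ref{lem:game}~ii) survive rewiring for every pair other than $\{a,c\}$}.

\subsection{Perturbations of finite rank}

The next lemma changes the angles between chosen vectors, at the cost of positivity.

\begin{lemma}\label{lem:bend}
Let $M$ be a unitary module and $J_0\subseteq S$. For $t\in J_0$ let $n_t\in K_t$ be a unit vector, and put $n_s=0$ for $s\notin J_0$. Let $P$ be a symmetric $S\times S$ matrix with zero diagonal, supported on $J_0\times J_0$. Suppose that every pair $s\neq t$ with $m_{st}<\infty$ satisfies one of the following:
\begin{enumerate}[label=\alph*)]
\item $P_{st}=0$, and both $n_s$ and $n_t$ are orthogonal to $K_s\cap K_t$;
\item $s,t\in J_0$, $e_sn_t\in\R n_s$, $e_tn_s\in\R n_t$, and $\ip{n_s}{n_t}+P_{st}=-\lambda_{st}$.
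\end{enumerate}
Let $F=\R^S/\ker P$, with spanning vectors $f_s$ and the form $\ip{f_s}{f_t}=P_{st}$. Then the orthogonal sum $M'=M\oplus F$ is a module, of the same index as $P$, with
\[
K'_s=\iota_s(K_s),\qquad\text{where }\iota_s(k)=k+\ip k{n_s}f_s.
\]
\end{lemma}

\begin{proof}
Put $n'_s=\iota_s(n_s)$. Let $e^0_s=e_s-\ip{\cdot}{n_s}n_s$, extended by zero on $F$, and define
\[
e'_s=e_s^0+\ip{\cdot}{n'_s}n'_s.
\]
Since $P_{ss}=0$, the map $\iota_s$ is an isometry, and $e'_s$ is a self-adjoint idempotent with image $K'_s$. Only the braid relations need checking.

In case a), the maps $\iota_s$ and $\iota_t$ agree on $K_s\cap K_t$. As $P_{st}=0$, they combine to an isometry from $K_s+K_t$ onto $E=K'_s+K'_t$. This isometry intertwines $e_s,e_t$ with $e'_s,e'_t$. Let $Z$ be the difference of the two sides of the braid relation on $M'$. Then $Z$ vanishes on $E$, has image in $E$, and has adjoint $\pm Z$. So its image lies in $E\cap E^\perp$, which is zero because $E$ is positive definite.

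In case b), the span of $n_s$ and $n_t$ is invariant under $e_s$ and $e_t$. The operators $e^0_s,e^0_t$ vanish on this span and on $F$, and they agree with $e_s,e_t$ on the orthogonal complement of the span in $M$. So they give a solution of the braid relation on $M'$. The unit vectors $n'_s,n'_t$ have inner product $-\lambda_{st}$, so they span a Euclidean plane $E$. On $E^\perp$ the operators $e'_s,e'_t$ equal $e^0_s,e^0_t$. On $E$ they are the projections onto $n'_s$ and $n'_t$, and Lemma \ref{lem:dihedral} applies.
\end{proof}

We keep the notation $n'_t=n_t+f_t$ for $t\in J_0$. We now prove Theorem \ref{thm:essential} for each of the kinds in Lemma \ref{lem:list}. By \eqref{eq:star}, there is a non-zero $\theta\in\R^J$ with $\theta^{\mathsf T}C_J\theta\leq0$. As $C_J$ has non-positive entries off the diagonal, we may take $\theta\geq0$.

\subsection{Subsets of kind (I)}

The labels $3$ partition $J$ into classes of size one or two. Let $M$ be the direct sum of one copy of $M_{\kappa^0}$ for each class. In the copy belonging to a class we make the following choices.
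\begin{itemize}
\item For a class $\{t\}$, put $z=\eps_t$ and $n_t=k_t(z)$.
\item For a class $\{a,b\}$, put $z=\eps_b-\eps_a$. Let $n_a$ and $n_b$ be the vectors of the arrows $az\xrightarrow{a}z\xrightarrow{b}bz$. Then $b$ fixes $az$, $a$ fixes $bz$, and $\ip{n_a}{n_b}=-\sqrt{q_a}/(q_a+1)=-\lambda_{ab}$.
\end{itemize}
In both cases, every $s\neq t$ fixes an endpoint of the arrow of $n_t$, so $n_t\perp K_s\cap K_t$. If $s,t\in J$ lie in different classes, then $s$ fixes both endpoints, so $e_sn_t=0$.

Take $J_0=J$. Put $P_{st}=-\lambda_{st}$ if $s,t\in J$ lie in different classes, and $P_{st}=0$ otherwise. Pairs from different classes satisfy b) of Lemma \ref{lem:bend}, and all other pairs satisfy a). In the resulting module $M'$, the vectors $n'_t$ have Gram matrix $C_J$. So $u=\sum\theta_tn'_t$ has $Q(u)\leq0$, and $u\neq0$ because the $n_t$ are linearly independent.

Suppose that $|J|\leq3$. The $J\times J$ block of $P$ is non-zero and has trace zero, and its determinant is non-positive. So $P$ has index one, and $M'$ is the required module.

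Suppose now that $J$ is $(3,4,3,4)$. Let the classes be $\{a,b\}$ and $\{c,d\}$, with parameters $q$ and $q'$, and let $m_{bc}=m_{da}=4$. Put $\lambda=\lambda_{bc}=\lambda_{da}$. Here $P$ has index two, and we must remove a negative direction. Let $z=\eps_b-\eps_a$ and $z'=\eps_d-\eps_c$, each in its own copy of $M_{\kappa^0}$, and put
\[
v=[z]+\frac{\sqrt q\,f_c-f_d}{\lambda\sqrt{q+1}},\qquad
v'=[z']+\frac{\sqrt{q'}\,f_a-f_b}{\lambda\sqrt{q'+1}}.
\]
The only arrows at $z$ are those of $n_a$ and $n_b$, and $\ip v{n'_t}=0$ for all four $t\in J$. So $v$ is orthogonal to every $K'_s$, and likewise so is $v'$. Moreover,
\[
Q(v)=Q(v')=1,\qquad
\ip v{v'}=\frac{\sqrt q+\sqrt{q'}}{\lambda\sqrt{(q+1)(q'+1)}}=\frac{\sqrt q+\sqrt{q'}}{\sqrt{q+q'}}>1.
\]
Hence $v-v'$ is negative. Its orthogonal complement is non-degenerate of index one and contains every $K'_s$. It is therefore a $J$-essential Lorentzian module.

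\subsection{Subsets of kind (II)}

Let $J=\{a,b,c\}$ with $m_{ac}=6$, so that $q_a=q_b=q_c$. Put
\[
N=\{s\in S-\{a,c\}: m_{sa}=3\text{ or }m_{sc}=3\}.
\]
Then $b\in N$. By \eqref{eq:star} and Lemma \ref{lem:list}, the affine diagram $(2,3,6)$ does not occur. So every $s\in N$ has both $m_{sa}\geq3$ and $m_{sc}\geq3$. We may therefore define an admissible $\kappa$ by
\[
\kappa_{as}=\kappa_{cs}=1,\quad\kappa_{sa}=4\cos^2(\pi/m_{sa}),\quad\kappa_{sc}=4\cos^2(\pi/m_{sc})\qquad(s\in N),
\]
and $\kappa=\kappa^0$ on all other pairs. In particular $\kappa_{ac}=\kappa_{ca}=0$.

Let $y=\eps_a-\eps_c$ and $z=\sum_{s\in N}\eps_s-\eps_a-\eps_c$. The points $\pm y,\pm z$ form an $\langle a,c\rangle$-orbit, with arrows
\[
y\xrightarrow{a}z,\qquad -z\xrightarrow{a}-y,\qquad -y\xrightarrow{c}z,\qquad -z\xrightarrow{c}y.
\]
Rewire $c$ at $y,-y$. On this orbit the $c$-arrows now coincide with the $a$-arrows, and the other $\langle a,c\rangle$-orbits are unchanged. So $e_a$ and $e_c$ still commute, and we have a unitary module $M$.

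Take $J_0=\{a,c\}$, let $n_a=n_c$ be the vector of the arrow $y\to z$, and put $P_{ac}=-1-\lambda_{ac}$. The pair $\{a,c\}$ satisfies b) of Lemma \ref{lem:bend}. All other pairs satisfy a), since every $s\notin\{a,c\}$ fixes $y$. As $P$ has index one, $M'$ is Lorentzian.

Let $k=k_b(z)\in K'_b$. Then $\ip k{n_a}=-\lambda_{ab}=-\lambda_{bc}$, so the vectors $n'_a,k,n'_c$ have Gram matrix $C_J$. Hence $u=\theta_an'_a+\theta_bk+\theta_cn'_c$ has $Q(u)\leq0$. Its component in $M$ is $(\theta_a+\theta_c)n_a+\theta_bk\neq0$. So $M'$ is $J$-essential.

\subsection{Subsets of kind (III)}

Let $a,c\in J$ be the pair with $m_{ac}=4$. All parameters in $J$ equal $2$, so $\lambda_{ac}=2/3$. This time we do not realise $C_J$ as a Gram matrix. We use two infinite paths of arrows instead.

\begin{lemma}\label{lem:tail}
There is a unitary module $M_1$ with a unit vector $n_a\in K_a$ and vectors $h_t\in K_t$, for $t\in J$, such that:
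\begin{enumerate}[label=\roman*)]
\item $e_cn_a=0$, and $n_a\perp K_s\cap K_a$ for all $s\notin\{a,c\}$;
\item $\ip{h_a}{n_a}=1$ and $Q(\sum_{t\in J}h_t)=2/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa_{ac}=1$ and $\kappa_{ca}=2$, and let $\kappa=\kappa^0$ on all other pairs. In $M_\kappa\oplus M_{\kappa^0}$, consider the point $z=\eps_a-\eps_c$ of the first summand and the point $y=\eps_a$ of the second. Their $\langle a,c\rangle$-orbits are
\[
acz\xrightarrow{a}cz\xrightarrow{c}z\xrightarrow{a}az
\qquad\text{and}\qquad y\xrightarrow{a}ay,
\]
and $c$ fixes $acz$, $az$, $y$ and $ay$. Rewire $a$ at $z,y$. The two paths become
\[
acz\xrightarrow{a}cz\xrightarrow{c}z\xrightarrow{a}ay
\qquad\text{and}\qquad y\xrightarrow{a}az.
\]
They are isomorphic to the old ones, so the braid relation for $\{a,c\}$ still holds. This defines $M_1$. Let $n_a$ be the vector of the arrow $y\to az$. Then i) holds, since $c$ fixes both endpoints and every $s\notin\{a,c\}$ fixes $y$.

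We next construct an infinite path $az=z_1\to z_2\to\cdots$ of arrows of $M_\kappa$ with labels in $J$. For $x\in\R^S$ put $\sigma(x)=\sum_{t\in J}x_t$. Since $J$ is a cycle,
\[
\sigma(tx)=\sigma(x)\quad(t\in J-\{c\}),\qquad\sigma(cx)=\sigma(x)+x_c.
\]
So $\sigma$ does not decrease along arrows labelled in $J$, and it increases strictly along $c$-arrows. Also, each $t\in J$ acts invertibly on the coordinates in $J$. At $z_1$ these coordinates are not all zero, and $\sigma(z_1)=0$. It follows that at every stage some coordinate in $J$ is positive, so the path can be continued forever.

The path avoids $z$. Indeed, $(z_1)_c=0$, and the $c$-coordinate can become negative only along a $c$-arrow, after which $\sigma>0$. But $z_c<0$ and $\sigma(z)=0$. So the path is unaffected by the rewiring.

Put $z_0=y$. For $i\geq0$ let $k_i=(\sqrt2\,[z_i]-[z_{i+1}])/\sqrt3$ be the vector of the arrow $z_i\to z_{i+1}$ of $M_1$, so that $k_0=n_a$. The following series converges absolutely and telescopes:
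\[
\sum_{i\geq0}2^{-i/2}k_i=\sqrt{2/3}\,[y].
\]
Let $h_t$ be the sum of the terms whose arrow has label $t$. Distinct $a$-arrows have orthogonal vectors, and $y\to az$ occurs only for $i=0$. This gives ii).
\end{proof}

Exchanging the roles of $a$ and $c$ gives a unitary module $M_2$ with vectors $n_c$ and $\tilde h_t$. Apply Lemma \ref{lem:bend} to $M_1\oplus M_2$, with $J_0=\{a,c\}$ and $P_{ac}=-2/3$. By Lemma \ref{lem:tail}~i), the pair $\{a,c\}$ satisfies b) and all other pairs satisfy a). The module $M'$ is Lorentzian. The vector
\[
u=\sum_{t\in J}\iota_t(h_t+\tilde h_t)=\sum_{t\in J}h_t+\sum_{t\in J}\tilde h_t+f_a+f_c
\]
is non-zero, and $Q(u)=\frac23+\frac23-\frac43=0$. So $M'$ is $J$-essential. This completes the proof of Theorem \ref{thm:essential}.\qed

\section{The Haagerup property for groups acting on buildings}\label{sec:proof}

To prove properness we cut a reduced word into blocks with non-spherical support. This device is taken from Caprace and Thom, who use it to prove decay of matrix coefficients \cite{CT}.

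\begin{lemma}\label{lem:growth}
Let $M$ be a $J$-essential Lorentzian module, and let $x\in M$ have $Q(x)=-1$. For all $B,D\geq1$ there is $N$ with the following property. If a word $s_1\cdots s_n$ has more than $N$ disjoint blocks of $D$ consecutive letters, each containing every letter of $J$, then $|\ip x{A_{s_n}\cdots A_{s_1}x}|>B$.
\end{lemma}

\begin{proof}
Put $x_0=x$, $x_i=A_{s_i}x_{i-1}$ and $d_i=\|e_{s_i}x_{i-1}\|$. Then
\[
Q(x_i)=Q(x_{i-1})-(1-q_{s_i}^{-2})d_i^2\leq Q(x_{i-1})-\tfrac34d_i^2.
\]
Suppose that $|\ip x{x_n}|\leq B$. The reverse Cauchy--Schwarz inequality gives $Q(x_n)\geq-B^2$, and hence
\begin{equation}\label{eq:energy}
\sum_id_i^2\leq4B^2.
\end{equation}

Let $u=\sum_{t\in J}u_t$, with $u_t\in K_t$, be non-zero with $Q(u)\leq0$. We claim that $|\ip{x_i}u|\geq\gamma$ for all $i$, where $\gamma>0$ does not depend on the word. First, $\ip xu\neq0$, because $x^\perp$ is positive definite. Let $s=s_i$. If $e_su=0$, then $\ip{x_i}u=\ip{x_{i-1}}u$. Otherwise put $r=\|e_sx_i\|$, so that $r\leq d_i\leq2B$. We have $Q((1-e_s)x_i)\leq-1-r^2$ and $Q((1-e_s)u)\leq-\|e_su\|^2$. Applying the reverse Cauchy--Schwarz inequality in $K_s^\perp$ and the usual one in $K_s$, we get
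\[
|\ip{x_i}u|\geq\big(\sqrt{1+r^2}-r\big)\|e_su\|\geq\big(\sqrt{1+4B^2}-2B\big)\|e_su\|.
\]
The claim follows by induction, as $S$ is finite.

Let $L=\max\{\|e_su_t\|:s\in S,\ t\in J\}$. Consider a block $s_{i+1}\cdots s_{i+D}$ that contains every letter of $J$. For every $j$ and every $t\in J$ we have $|\ip{x_j-x_{j-1}}{u_t}|\leq2Ld_j$. If $s_j=t$, we also have $|\ip{x_{j-1}}{u_t}|\leq Ld_j$. Hence $|\ip{x_i}{u_t}|\leq2L(d_{i+1}+\dots+d_{i+D})$ for all $t\in J$, and so
\[
\gamma^2\leq4L^2|J|^2D\,(d_{i+1}^2+\dots+d_{i+D}^2).
\]
By \eqref{eq:energy}, there are at most $16B^2L^2|J|^2D/\gamma^2$ disjoint blocks of this kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For each minimal non-spherical $J$, take a $J$-essential module from Theorem \ref{thm:essential}, and a vector $x^J$ in it with $Q(x^J)=-1$. By Theorem \ref{thm:splice}, the associated space $V^J(\Delta)$ has index one. So $\Aut(\Delta)$ acts continuously on $\mathbb H(V^J(\Delta))$. By Lemma \ref{lem:cnd}, the invariant kernel
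\[
\psi(c,d)=\sum_J\log|\ip{x^J_c}{x^J_d}|=\sum_J\log|\ip{x^J}{A_{\delta(c,d)}x^J}|
\]
is conditionally negative definite. Each of its terms is non-negative.

Choose $D$ greater than the length of every element of every finite $W_I$. Cut a reduced expression for $w=\delta(c,d)$ into $\lfloor\ell(w)/D\rfloor$ blocks of length $D$ and a remainder. The letters of a block form a non-spherical set, so they contain some minimal non-spherical $J$. There are finitely many such $J$. By the pigeonhole principle and Lemma \ref{lem:growth}, $\psi(c,d)\to\infty$ as $\ell(\delta(c,d))\to\infty$.

Fix a chamber $c$. Since $\Delta$ is locally finite, the function $g\mapsto\psi(c,gc)$ on $\Aut(\Delta)$ is proper. It is also locally constant and conditionally negative definite, so $\Aut(\Delta)$ has the Haagerup property. The terms of $\psi$ are the values of $\log\cosh$ at the distances in the spaces $\mathbb H(V^J(\Delta))$. So the action on their product is metrically proper.
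\end{proof}

For the converse we need Kassabov's criterion \cite{Kas} without chamber-transitivity. We include the short argument.

\begin{lemma}\label{lem:T}
Let $G$ be as in Corollary \ref{cor:B}, and let $R$ be a residue of type $J$ with $C_J$ positive definite. Then the stabiliser $G_R$ has Property (T).
\end{lemma}

\begin{proof}
The subgroup $G_R$ is open, hence unimodular, and it has finitely many orbits on $R$. Let $c_1,\dots,c_r$ represent them, and let $\mu$ be a Haar measure. Let $\mathcal H$ be a unitary representation of $G_R$ with almost invariant vectors, viewed as a real Hilbert space. Let $M$ be the space of equivariant maps $f\colon R\to\mathcal H$, with $\|f\|^2=\sum_i\|f(c_i)\|^2/\mu(G_{c_i})$.

The Hecke algebra of $W_J$ acts on $M$ by $T_sf(c)=\sum_{\delta(c,d)=s}f(d)$. By unimodularity, $\ip{T_sf}{f'}$ is the sum of $\ip{f(d)}{f'(c)}/\mu(G_c\cap G_d)$ over the orbits of pairs with $\delta(c,d)=s$. So $T_s$ is self-adjoint, and $e_s=(q_s-T_s)/(q_s+1)$ is an orthogonal projection.

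All labels in $J$ are finite, since $C_J$ is positive definite. Decomposing $M$ by Lemma \ref{lem:dihedral} gives $\ip{e_sf}{e_tf}\geq-\lambda_{st}\|e_sf\|\|e_tf\|$ for $s\neq t$. Let $\mathcal L=\sum_{s\in J}e_s$, and let $\nu>0$ be the least eigenvalue of $C_J$. Then
\[
\|\mathcal Lf\|^2\geq\sum_{s,t\in J}C_{st}\|e_sf\|\|e_tf\|\geq\nu\ip{\mathcal Lf}f.
\]
So the spectrum of $\mathcal L$ lies in $\{0\}\cup[\nu,\infty)$.

Given a sufficiently invariant unit vector $\xi\in\mathcal H$, define $f\in M$ by letting $f(c_i)$ be the average of $\xi$ over $G_{c_i}$. Then $f$ is close to $\xi$ on the $c_i$ and their neighbours, so $\ip{\mathcal Lf}f<\nu\|f\|^2$. Hence $\ker\mathcal L\neq0$. A non-zero element of this kernel is constant on $R$, and its value is an invariant vector.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
The Haagerup property is inherited by closed subgroups, and a group that has it together with Property (T) is compact. So i) implies ii). The stabiliser in $G$ of an infinite residue is not compact, so Lemma \ref{lem:T} shows that ii) implies iii). Finally, iii) implies i) by Theorem \ref{thm:A}.
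\end{proof}

\section{Application to Kac--Moody groups}\label{sec:KM}

Let $\Lambda$ be a minimal split Kac--Moody group over $\F_q$ \cite{Tits}, with Weyl group $(W,S)$. Its labels lie in $\{2,3,4,6,\infty\}$. We use the following facts \cite{Rem,CR}.
\begin{itemize}
\item $\Lambda$ acts chamber-transitively on two buildings $\Delta_+,\Delta_-$ of type $(W,S)$, with all parameters equal to $q$. The stabiliser of a pair in $\Delta_+\times\Delta_-$ is finite.
\item Let $G_\pm$ be the closure of the image of $\Lambda$ in $\Aut(\Delta_\pm)$. If $\sum_{w\in W}q^{-\ell(w)}<\infty$, then the image of $\Lambda$ in $G_+\times G_-$ is a lattice.
\item The same statements hold for the Levi subgroup $\Lambda_J$ of any $J\subseteq S$, with $W_J$ in place of $W$.
\end{itemize}

\begin{lemma}\label{lem:table}
Let $J\subseteq S$ be compact hyperbolic. Then $J$ appears in the table of Corollary \ref{cor:C}, and $C_J$ is positive definite if and only if $q>q_{\max}$.
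\end{lemma}

\begin{proof}
The table lists the eleven hyperbolic triangles with labels in $\{2,3,4,6\}$ and the three diagrams of higher rank. Let $B$ be the $J\times J$ matrix with zero diagonal and other entries $2\cos(\pi/m_{st})$, and let $\rho$ be its largest eigenvalue. Then $C_J=1-\frac{\sqrt q}{q+1}B$, which is positive definite if and only if $\sqrt q+1/\sqrt q>\rho$. To three decimal places, the values of $\rho$ are as follows.
\[
\begin{array}{lc|lc|lc}
(3,3,3,3,4)&2.194&(2,6,6)&2.449&(3,6,6)&3.000\\
(3,3,3,4)&2.228&(3,3,6)&2.524&(4,4,6)&3.045\\
(2,4,6)&2.236&(3,4,4)&2.562&(4,6,6)&3.257\\
(3,3,4)&2.288&(3,4,6)&2.785&(6,6,6)&3.464\\
(3,4,3,4)&2.414&(4,4,4)&2.828&&
\end{array}
\]
For $q=2,3,4,5,7,8,9,11$, the values of $\sqrt q+1/\sqrt q$ are $2.121$, $2.309$, $2.500$, $2.683$, $3.024$, $3.182$, $3.333$ and $3.618$. Comparing the two lists gives the result.
\end{proof}

The ranges $q>q_{\max}$ are those in which Property (T) is proved in \cite{CT}.

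\begin{proof}[Proof of Corollary \ref{cor:C}]
It is enough to test \eqref{eq:star} on minimal non-spherical subsets, and those of rank two never have $C_J$ positive definite. So by Lemmas \ref{lem:list} and \ref{lem:table}, the stated condition is equivalent to \eqref{eq:star}.

Suppose that it holds. The proof of Theorem \ref{thm:A} gives kernels $\psi_\pm$ on $\Delta_\pm$. Fix chambers $c_\pm$. Then $g\mapsto\psi_+(c_+,gc_+)+\psi_-(c_-,gc_-)$ is a conditionally negative definite function on $\Lambda$. It is proper because $(c_+,c_-)$ has finite stabiliser.

Suppose that it fails, and take a minimal non-spherical $J$ with $C_J$ positive definite. We claim that $\sum_{w\in W_J}q^{-\ell(w)}<\infty$. If $J$ is affine, then $W_J$ has polynomial growth. Otherwise $q\geq3$, by Lemma \ref{lem:table}. Replacing the labels around the cycle by $\infty$ exhibits $W_J$ as a quotient of a right-angled Coxeter group. In ranks $3$, $4$ and $5$, that group has growth rate $2$, $1+\sqrt2$ and $(3+\sqrt5)/2$ respectively. These are all less than $3$, which proves the claim.

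So, modulo a finite normal subgroup, $\Lambda_J$ is a lattice in a product of two closed chamber-transitive groups of automorphisms of buildings of type $J$. Both factors have Property (T), by Lemma \ref{lem:T}. Hence the infinite subgroup $\Lambda_J$ has Property (T), and $\Lambda$ does not have the Haagerup property.
\end{proof}

\begin{thebibliography}{CCJJV01}

\bibitem[AB08]{AB} P. Abramenko and K. S. Brown. \emph{Buildings: Theory and Applications}. Grad. Texts in Math. 248, Springer, 2008.

\bibitem[Ash20]{Ash20} C. J. Ashcroft. Link conditions for cubulation. arXiv preprint, 2020.

\bibitem[Ash21]{Ash21} C. J. Ashcroft. Link conditions for the Haagerup property. arXiv preprint, 2021.

\bibitem[BB05]{BB} A. Bj\"orner and F. Brenti. \emph{Combinatorics of Coxeter Groups}. Grad. Texts in Math. 231, Springer, 2005.

\bibitem[BM89]{BM} D. Barbasch and A. Moy. A unitarity criterion for $p$-adic groups. \emph{Invent. Math.} 98 (1989).

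\bibitem[BS94]{BoS} M. Bo\.zejko and R. Speicher. Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces. \emph{Math. Ann.} 300 (1994).

\bibitem[BS20]{BeS} M. Bestvina and G. Savin. Bounded contractions for affine buildings. \emph{Proc. Amer. Math. Soc.} 148 (2020).

\bibitem[CCJJV01]{CCJJV} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette. \emph{Groups with the Haagerup Property}. Progr. Math. 197, Birkh\"auser, 2001.

\bibitem[CIK71]{CIK} C. W. Curtis, N. Iwahori and R. Kilmoyer. Hecke algebras and characters of parabolic type of finite groups with $(B,N)$-pairs. \emph{Publ. Math. IH\'ES} 40 (1971).

\bibitem[CLT26]{CLT} P.-E. Caprace, A. Lou\'e and A. Thom. Metric structure in Hecke-induced modules for groups acting on buildings. arXiv:2611.30901, 2026.

\bibitem[CR09]{CR} P.-E. Caprace and B. R\'emy. Simplicity and superrigidity of twin building lattices. \emph{Invent. Math.} 176 (2009).

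\bibitem[CT26]{CT} P.-E. Caprace and A. Thom. On the Howe--Moore property for automorphism groups of buildings. arXiv:2606.27993, 2026.

\bibitem[Dav08]{Dav} M. W. Davis. \emph{The Geometry and Topology of Coxeter Groups}. Princeton University Press, 2008.

\bibitem[Deo87]{Deo} V. V. Deodhar. On some geometric aspects of Bruhat orderings II. The parabolic analogue of Kazhdan--Lusztig polynomials. \emph{J. Algebra} 111 (1987).

\bibitem[DJ02]{DJ} J. Dymara and T. Januszkiewicz. Cohomology of buildings and their automorphism groups. \emph{Invent. Math.} 150 (2002).

\bibitem[FH64]{FeH} W. Feit and G. Higman. The nonexistence of certain generalized polygons. \emph{J. Algebra} 1 (1964).

\bibitem[FH74]{FaH} J. Faraut and K. Harzallah. Distances hilbertiennes invariantes sur un espace homog\`ene. \emph{Ann. Inst. Fourier} 24 (1974).

\bibitem[GP00]{GP} M. Geck and G. Pfeiffer. \emph{Characters of Finite Coxeter Groups and Iwahori--Hecke Algebras}. Oxford University Press, 2000.

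\bibitem[GRO19]{GRO} Z. Grinbaum-Reizis and I. Oppenheim. Curvature criterion for vanishing of group cohomology. arXiv:1912.05839, 2019.

\bibitem[HP98]{HP} F. Haglund and F. Paulin. Simplicit\'e de groupes d'automorphismes d'espaces \`a courbure n\'egative. In \emph{The Epstein Birthday Schrift}, Geom. Topol. Monogr. 1, 1998.

\bibitem[Hum90]{Hum} J. E. Humphreys. \emph{Reflection Groups and Coxeter Groups}. Cambridge University Press, 1990.

\bibitem[Kas11]{Kas} M. Kassabov. Subspace arrangements and property T. \emph{Groups Geom. Dyn.} 5 (2011).

\bibitem[KS73]{KS} R. Kilmoyer and L. Solomon. On the theorem of Feit--Higman. \emph{J. Combin. Theory Ser. A} 15 (1973).

\bibitem[MS10]{MS} R. Meyer and M. Solleveld. Resolutions for representations of reductive $p$-adic groups via their buildings. \emph{J. Reine Angew. Math.} 647 (2010).

\bibitem[Opp24]{Opp} I. Oppenheim. Property (T) for groups acting on affine buildings. arXiv:2410.05716, 2024.

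\bibitem[Par06]{Par} J. Parkinson. Buildings and Hecke algebras. \emph{J. Algebra} 297 (2006).

\bibitem[R\'em99]{Rem} B. R\'emy. Construction de r\'eseaux en th\'eorie de Kac--Moody. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 329 (1999).

\bibitem[Tit87]{Tits} J. Tits. Uniqueness and presentation of Kac--Moody groups over fields. \emph{J. Algebra} 105 (1987).

\end{thebibliography}
\end{document}
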